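\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{fact}{Fact}

\newcommand{\p}[1]{\medskip\noindent{\bf #1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\pih}{\widehat{\pi}_1}
\newcommand{\GT}{\widehat{\mathrm{GT}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\mov}{mov}

\begin{document}

\title{Profinite superrigidity of braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
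\maketitle

\begin{abstract}
Let $\Pi$ be the profinite completion of the pure braid group on $n\geq 4$ strands modulo its center, and let $X$ be any smooth complex quasi-projective variety. We show that every open homomorphism $\pih(X)\to\Pi$ with finitely generated kernel is induced by a morphism $X\to M_{0,n+1}$, up to an element of the Grothendieck--Teichm\"uller group. So is every open homomorphism that does not factor through a variety of dimension less than $n-2$. No Galois action is assumed.
\end{abstract}

\section{Introduction}

The \emph{braid group} $B_n$ has generators $s_1,\dots,s_{n-1}$, with $s_is_js_i=s_js_is_j$ when $|i-j|=1$ and $s_is_j=s_js_i$ otherwise. Write $Z$ for its center and $PB_n$ for the pure braid group. Fix $n\geq4$, put $m=n+1$, and let $S$ be the sphere with $m$ punctures. Then $\Gamma=PB_n/Z$ is the pure mapping class group of $S$. It is also the fundamental group of the moduli space $M=M_{0,m}$ of $m$ labeled points on $\mathbb{P}^1$, a smooth affine variety of dimension $n-2$.

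Leininger and Margalit \cite{lm}, building on work of Korkmaz \cite{ko} and Charney--Crisp \cite{cc}, determined the isomorphisms between finite index subgroups of $B_n$. Modulo the center, these come from holomorphic or antiholomorphic maps between finite covers of $M$. We show that this rigidity persists when one of the covers is replaced by an arbitrary variety, and the groups are known only through their finite quotients.

A \emph{variety} will be smooth, connected and quasi-projective over $\C$. We write $\pih(X)$ for the profinite completion of $\pi_1(X)$, and $\Pi$ for that of $\Gamma$. Homomorphisms of profinite groups are continuous, and finite generation is meant topologically. A homomorphism is \emph{open} if its image is open. Two homomorphisms are \emph{conjugate} if they differ by an inner automorphism of the target.

A homomorphism defined on $\pi_1(X)$ or $\pih(X)$ is \emph{compressible} if it is trivial on the fundamental group of the general fiber of some morphism $X^\circ\to Y$. Here $X^\circ$ is a dense Zariski open subset of $X$, the general fiber is connected, and $\dim Y<n-2$. Let $\GT$ be the profinite Grothendieck--Teichm\"uller group.

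\begin{main}
Suppose $n\geq4$. Let $X$ be a variety and let $\alpha:\pih(X)\to\Pi$ be an open homomorphism. Assume that either
\begin{enumerate}
\item[(i)] the kernel of $\alpha$ is finitely generated, or
\item[(ii)] $\alpha$ is not compressible.
\end{enumerate}
Then there are a unique morphism $y:X\to M$ and a unique $\sigma\in\GT$ such that $\alpha$ is conjugate to $\sigma\circ y_*$. The morphism $y$ is dominant if and only if {\rm(ii)} holds.
\end{main}

Thus dominant morphisms $X\to M$ correspond bijectively to $\GT$-orbits of conjugacy classes of open incompressible homomorphisms. This has the form of Grothendieck's anabelian conjecture for morphisms, but the ground field is $\C$, where there is no Galois group to act. For $n=4$, every open homomorphism is either algebraic up to $\GT$ or compressible to a curve.

Serre \cite{se} showed that $\pih(X)$ does not determine $\pi_1(X)$ in general. For braid groups the main theorem gives the following. Here $\Mod^+(S)$ is the orientation preserving mapping class group. A group is \emph{good} if it has the same cohomology as its profinite completion, for all finite coefficient modules.

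\begin{cor}\label{c1}
Let $\Delta$ be one of $PB_n$, $PB_n/Z$, $B_n/Z$, $\Mod^+(S)$, with $n\geq4$. Let $X$ be a variety such that $G=\pi_1(X)$ is residually finite and $\widehat G\cong\widehat\Delta$. Then there is an injection $G\to\Delta$ inducing an isomorphism of profinite completions. Moreover $G\cong\Delta$ if $n=4$, or if $X$ is aspherical and $G$ is good.
\end{cor}

A variety is \emph{very affine} if it is isomorphic to a closed subvariety of some $(\C^*)^N$. Examples are $M$ and all complements of essential hyperplane arrangements.

\begin{cor}\label{c2}
A very affine variety $X$ with $\pih(X)\cong\Pi$ is isomorphic to a closed subvariety of $M$. If also $\dim X\geq n-2$, then $X\cong M$.
\end{cor}

\begin{cor}\label{c3}
Let $X$ be a variety, and let $\pi_1(X)\to\Gamma$ be a homomorphism whose image has finite index. If it has finitely generated kernel, or is not compressible, then it is induced by a holomorphic or antiholomorphic map $X\to M$.
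\end{cor}

The group $\GT$ enters through the following theorem, which is all that we use about it. For a finite set $J$, let $M_J$ be the moduli space of points of $\mathbb P^1$ labeled by $J$, and let $\Pi_J=\pih(M_J)$. The actions go back to Drinfeld \cite{dr} and Ihara. The last assertion is due to Hoshi, Minamide and Mochizuki \cite[Corollary C]{hmm}, extending Harbater--Schneps \cite{hs}.

\begin{thm}\label{gt}
For $|J|\geq4$, the group $\GT$ embeds in $\Out(\Pi_J)$. These outer actions commute with relabeling and forgetting points, and they are scalar on the abelianization. If $|J|\geq5$, then $\Out(\Pi_J)=\GT\times\Sym(J)$.
\end{thm}

\p{Other braid groups.} The main theorem fails for $n=3$. A once-punctured elliptic curve has the same fundamental group as $M_{0,4}$, but it has no nonconstant morphism to $M_{0,4}$. Also, $B_n$ is absent from Corollary~\ref{c1}. Nyberg-Brodda \cite{nb} has shown that for $n\geq4$ it is not determined by its finite quotients among finitely generated residually finite groups.

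\p{Historical background.} Theorem~\ref{gt} is the case of the main theorem in which $X=M$ and $\alpha$ is an isomorphism. Minamide and Nakamura \cite{mn} used it to compute $\Out(\widehat B_n)$. Mochizuki \cite{mo} proved the anabelian conjecture for dominant morphisms to hyperbolic curves over sub-$p$-adic fields. Boggi and Funar \cite{bf} proved an anabelian theorem for isomorphisms between level structures on moduli spaces, assuming Galois equivariance and the preservation of curve stabilizers.

Over $\C$, Hughes, Llosa Isenrich, Py, Stover and Vidussi \cite{hl} recovered fibrations over curves from the profinite completion of a K\"ahler group, and deduced profinite rigidity theorems for products of surface groups. Suciu \cite{su} treats the corresponding jump loci for quasi-projective varieties. For discrete groups, our models are the rigidity theorem of Siu \cite{si}, its analog for Teichm\"uller space by Daskalopoulos and Mese \cite{dm}, and the dichotomy of Corlette and Simpson \cite{cs}. Those proofs use harmonic maps, which are not available for a homomorphism to a profinite group.

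Several ingredients adapt earlier ideas. Lemma~\ref{pencil} is a version of the detection of fibrations in \cite{hl,su}. The calculation in Proposition~\ref{p1} is a case of Bol's classification of hexagonal webs \cite{bol}. Lemmas~\ref{vertex} and~\ref{cusp} are in the spirit of work of Hoshi--Mochizuki \cite{hm} and Boggi \cite{bo} on profinite Dehn twists. Proposition~\ref{p2} is modeled on the injectivity theorems for automorphisms of configuration space groups in \cite{hs,hm}.

\p{Outline of proof.} Each way of keeping four of the $m$ points gives a free quotient of $\Pi$, and hence a map from $X$ to a curve. The relations among these maps are rigid enough to produce cross-ratios on $X$.

\emph{Proposition 1}: There is a morphism $y:X\to M$ with $\alpha^*$ proportional to $y^*$ on $H^1$.

The difficulty is to pass from cohomology to the whole group. We do this by following loops along the boundary of $X$.

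\emph{Proposition 2}: If $y$ is dominant, then $\alpha$ is determined by its images under the maps that forget one point.

This uniqueness allows us to descend $\alpha$ from $X$ to $M$.

\emph{Proposition 3}: If $y$ is dominant, then $\alpha$ is conjugate to $\sigma y_*$.

When the kernel is finitely generated, we apply Proposition 3 in the opposite direction, to a finite cover of $M$.

\emph{Proposition 4}: If $\ker\alpha$ is finitely generated, then $\alpha$ is conjugate to $\sigma y_*$.

\section{The proof}

Put $[k]=\{1,\dots,k\}$. For $J\subset[m]$, we write $p_J$ for the forgetful maps $M\to M_J$ and $\Pi\to\Pi_J$. For $y:X\to M$ we put $y_J=p_Jy$. The letter $I$ always denotes a set of four points, so that $M_I\cong\mathbb P^1-\{0,1,\infty\}$. Conjugation by $x$ is written $c_x$.

\p{Free profinite groups.} The following is standard; see \cite{rz}, in particular Theorem 9.1.12 there for the last sentence.

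\begin{fact}\label{free}
Let $F$ be free profinite of finite rank $r\geq2$. Its closed subgroups have cohomological dimension at most $1$, so $F$ is torsion free. An open subgroup of index $k$ is free of rank $1+k(r-1)$ and has trivial centralizer. Finitely generated profinite groups are Hopfian, so every open endomorphism of $F$ is an automorphism. If $F$ is the completed fundamental group of a punctured sphere, then its \emph{cusp subgroups}, the conjugates of the closures of the peripheral cyclic subgroups, are isomorphic to $\Zh$, are self-normalizing, and pairwise intersect trivially.
\end{fact}

\begin{lem}\label{normal}
Let $L$ be a closed subgroup of a free profinite group, and let $K$ be a finitely generated closed normal subgroup of $L$. If $L/K$ has an open homomorphism to $\Zh$, then $K=1$.
\end{lem}

\begin{proof}
Choose $x\in L$ mapping to a generator of the image in $\Zh$. If $K\neq1$, then $H^1(K_0,\F_\ell)\neq0$ for some open subgroup $K_0<K$ and some prime $\ell$. Since $K$ is finitely generated, a power $x^e$ normalizes $K_0$ and acts trivially on the finite group $H^1(K_0,\F_\ell)$. Together $K_0$ and $x^e$ generate a closed subgroup $K_0\rtimes\Zh$. Its second cohomology surjects onto $H^1(\Zh,H^1(K_0,\F_\ell))\neq0$, contrary to Fact~\ref{free}.
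\end{proof}

\p{Forgetting punctures.} Write $q_i=p_{[m]-i}$, and let $N_i$ be its kernel. The Birman exact sequence stays exact after completion \cite[Proposition 2.2]{mt}. So $N_i=\pih(S_i)$, where $S_i$ is $S$ with the puncture $i$ filled in. The outer action of $\Pi/N_i$ on $N_i$ extends that of the pure mapping class group of $S_i$. The same applies to each $\Pi_J$.

By induction, $\pi_1(M_J)$ embeds in $\Pi_J$, the group $\Pi_J$ is torsion free, and its open subgroups have trivial centralizer. The last property has two formal consequences.

\begin{enumerate}
\item[(A)] Two open homomorphisms to $\Pi_J$ that agree on an open subgroup are equal.
\item[(B)] Let $\HH$ be open and normal in $\G$, and let $\alpha:\HH\to\Pi_J$ be open. If $\alpha c_g$ is conjugate to $\alpha$ for every $g\in\G$, then $\alpha$ extends to $\G$. The extension sends $g$ to the unique $x$ with $\alpha c_g=c_x\alpha$.
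\end{enumerate}

\begin{lem}\label{tower}
Let $K$ be a finitely generated closed normal subgroup of an open subgroup $U<\Pi$. If $p_{\{1,2,3,j\}}(K)=1$ for all $j\geq4$, then $K=1$.
\end{lem}

\begin{proof}
Otherwise take the least $k$ with $p_{[k]}(K)\neq1$. Let $L$ be the intersection of $p_{[k]}(U)$ with the free group $\ker(\Pi_{[k]}\to\Pi_{[k-1]})$. Then $p_{[k]}(K)$ is normal in $L$, and the quotient has open image in $\Pi_{\{1,2,3,k\}}$. This contradicts Lemma~\ref{normal}.
\end{proof}

\p{Twist groups.} Let $c$ be a curve in $S$ enclosing exactly the punctures $i$ and $j$, and let $T_c$ be its Dehn twist. The conjugates in $\Pi$ of $\overline{\langle T_c\rangle}$ are the \emph{twist groups of type $\{i,j\}$}. Since $T_c$ pushes $i$ around $j$, these are the cusp subgroups of $N_i$ at $j$, and also those of $N_j$ at $i$. The stabilizer of $c$ in $\Gamma$ centralizes $T_c$ and surjects onto $\pi_1(M_{[m]-i})$. Combining this with Fact~\ref{free} gives:

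\begin{fact}\label{twist}
Let $t$ be a twist group of type $\{i,j\}$. Its normalizer, and the centralizer of each of its nontrivial elements, are one and the same group $C(t)$. Both $q_i$ and $q_j$ map $C(t)$ surjectively, with kernel $t$. The group $t$ injects into the abelianization of $\Pi$. For $k\neq i,j$, the map $q_k$ takes $t$ isomorphically onto a twist group, and takes $C(t)$ onto $C(q_kt)$.
\end{fact}

In $\Pi_I$ the twist groups are the cusp subgroups, and $C(t)=t$. By Fact~\ref{twist}, there is an isomorphism $\theta_t:\Pi/N_j\to\Pi/N_i$ with $\theta_tq_j=q_i$ on $C(t)$. Every other twist group of the same type is $xtx^{-1}$ for some $x\in N_j$, and
\begin{equation}\label{theta}
\theta_{xtx^{-1}}=c_{q_i(x)}\,\theta_t .
\end{equation}

\p{Invariant conjugacy classes.} A \emph{positive multitwist} is a nonempty product of positive powers of Dehn twists about disjoint essential curves.

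\begin{lem}\label{vertex}
Let $\tau$ be a positive multitwist on $S_i$, and let $c$ be one of its curves. Let $A$ and $B$ be the closures in $N_i$ of the fundamental groups of the two sides of $c$. Suppose that $g\in N_i$ generates a pro-$\ell$ group and that $\tau$ fixes its conjugacy class. Then $g$ is conjugate into $A$ or $B$.
\end{lem}

\begin{proof}
Suppose not. By compactness, there is an open normal subgroup $N'<N_i$ such that $g$ is not conjugate into $A$ or $B$ modulo $N'$. Put $N''=\langle g\rangle N'$. The quotient $N''/N'$ is a nontrivial cyclic $\ell$-group, so there is a homomorphism $\chi:N''/N'\to\Z/\ell$ with $\chi(g)=1$. The intersection of $N''$ with a conjugate of $A$ or $B$ has proper image in $N''/N'$, so $\chi$ kills it.

Let $S''\to S_i$ be the finite cover given by $N''$, and let $c_1,\dots,c_k$ be the components of the preimages of the curves of $\tau$. The class $\chi\in H^1(S'',\F_\ell)$ vanishes on each component of the complement of the preimage of $c$. It is therefore a linear combination of the intersection pairings $\langle\,\cdot\,,c_j\rangle$. Hence the class $[g]\in H_1(S'',\Z_\ell)$ satisfies $\langle[g],c_j\rangle\neq0$ for some $j$.

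A power of $\tau$ lifts to a positive multitwist on $S''$. It acts on homology by $1+\nu$, where
\[ \nu(x)=\sum_j n_j\langle x,c_j\rangle c_j,\qquad n_j>0,\qquad \nu^2=0. \]
The conjugacy class of $g$ in $N_i$ meets $N''$ in finitely many $N''$-classes. So the orbit of $[g]$ under $1+\nu$ is finite, and $\nu[g]=0$. Over $\Q$, the kernel of $\nu$ is cut out by the equations $\langle x,c_j\rangle=0$, as one sees by pairing $\nu(x)$ with $x$. The same then holds over $\Q_\ell$, which is a contradiction.
\end{proof}

\begin{lem}\label{cusp}
Let $g\in N_i$ be nontrivial. If the centralizer of $g$ in $\Pi$ has open image in $\Pi/N_i$, then $g$ lies in a twist group of type $\{i,j\}$ for some $j$.
\end{lem}

\begin{proof}
By Fact~\ref{free}, it suffices to treat a nontrivial $\ell$-primary component of $g$, so assume that $g$ is pro-$\ell$. Its conjugacy class is fixed by a positive power of every Dehn twist on $S_i$.

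Let $x_1,\dots,x_n$ be standard peripheral generators of $\pi_1(S_i)$, with product $1$. Apply Lemma~\ref{vertex} to the curve enclosing $x_1$ and $x_2$. After conjugating and renumbering cyclically, we have $g=g(x_1,\dots,x_s)\in\overline{\langle x_1,\dots,x_s\rangle}$ with $s\leq n-2$. Take $s$ minimal, and suppose $s\geq2$. Put
\[ g'=g(x_1,\dots,x_{s-1},1),\qquad g''=g(1,\dots,1,x_s). \]
The element $w=x_sx_{s+1}$ is represented by a simple curve, and $x_1,\dots,x_s,w$ are part of a free basis. Twisting about this curve shows that, for some $k>0$, the element $g$ is conjugate to $g(x_1,\dots,x_{s-1},w^kx_sw^{-k})$.

Let $N_i$ act on a finite set $\Omega$, and write $\mov(h)$ for the number of points moved by $h$. Define a new action on $\Omega\times\Z/(k+1)$. The generators $x_1,\dots,x_s$ act as before on $\Omega\times\{0\}$ and trivially elsewhere, $w$ shifts the second coordinate, and the remaining basis elements act trivially. Now $w^kx_sw^{-k}$ has support disjoint from that of $x_1,\dots,x_{s-1}$. Comparing the two conjugate elements gives, on $\Omega$,
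\[ \mov(g)=\mov(g')+\mov(g''). \]

If $g'$ and $g''$ were both nontrivial, the regular action of a suitable finite quotient would give $\mov(g)=2|\Omega|$. So one of them is trivial. Call the other $g^*$. Then $g$ has a fixed point on every finite set on which $g^*$ does. Hence $g$ is conjugate into every open subgroup containing $g^*$, and by compactness into $\overline{\langle g^*\rangle}$. Minimality of $s$ excludes $g^*=g'$. So $g$ is conjugate into $\overline{\langle x_s\rangle}$.
\end{proof}

An element of $\bigcap_jN_j$ is called \emph{Brunnian}.

\begin{lem}\label{brun}
Let $x\in\Pi$. Suppose that, for some $i$, the closed subgroup generated by $q_i(x)$ contains a conjugate of a positive multitwist. Then no nontrivial Brunnian element commutes with $x$.
\end{lem}

\begin{proof}
Suppose that $g$ is such an element. After conjugating both elements and taking profinite powers, we may assume that $q_i(x)$ is a positive multitwist and that $g$ is pro-$\ell$. By Lemma~\ref{vertex}, $g$ is conjugate into the group $A$ of one side of an essential curve in $S_i$. Let $j$ be a puncture on the other side. The standard generators of $A$ remain part of a free basis when $j$ is filled in, so $q_j$ is injective on $A$. Since $q_j(g)=1$, we get $g=1$.
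\end{proof}

\p{Pencils.} We will use the following facts about varieties; see \cite{gm,ve}.

\begin{fact}\label{top}
A dominant morphism induces a map on $\pi_1$ whose image has finite index. This map is onto for an open immersion, and also for the inclusion of a general hyperplane section of a variety of dimension at least two. Every morphism is a locally trivial fibration over a dense open subset of its image. In particular, a component of a general fiber carries a finitely generated normal subgroup of the fundamental group of the source.
\end{fact}

A \emph{pencil} is a surjective morphism $f:X\to C$ onto a smooth curve, with connected general fiber. It is determined by the subfield $\C(C)$, which is algebraically closed in $\C(X)$. The subfields of two distinct pencils are algebraically independent.

\begin{lem}\label{pencil}
Every open homomorphism $\varphi:\pih(X)\to\Pi_I$ factors through $f_*$ for some pencil $f$.
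\end{lem}

\begin{proof}
The image $Q$ is a nonabelian free profinite group. Let $\chi$ be a character of $Q$ of finite order. By the Chevalley--Weil formula, the rationalized abelianization of $\ker\chi$ contains the regular representation of $Q/\ker\chi$. Hence $H^1(X,\C_\chi)\neq0$. These characters form an infinite divisible group. Their Zariski closure in $\Hom(\pi_1(X),\C^*)$ is thus a torus of positive dimension, contained in the closed set
\[ \Sigma=\{\chi: H^1(X,\C_\chi)\neq0\}. \]
By Arapura's theorem \cite[\S V.1]{ar}, each positive dimensional component of $\Sigma$ through $1$ is $f^*\Hom(\pi_1(C),\C^*)$ for some pencil $f:X\to C$; see also \cite{acm}. Take a component containing our torus.

A general fiber of $f$ gives a finitely generated closed normal subgroup of $Q$, which is killed by every character of finite order. By Lemma~\ref{normal} it is trivial. So $\varphi$ induces a homomorphism on $\pih(C^\circ)$, where $C^\circ\subset C$ is an open set over which $f$ is a fibration. A loop around a point of $C-C^\circ$ has a power that lifts to a small loop around a divisor of $X$. Since $Q$ is torsion free, all these loops are killed.
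\end{proof}

\p{Construction of the morphism.} Let $\Omega(X)$ be the space of $1$-forms with logarithmic poles on a normal crossing compactification of $X$. Let $\Omega_0(X)$ be the subspace of forms without poles. By Deligne \cite{de}, these forms are closed, and
\begin{equation}\label{hodge}
H^1(X,\C)=\Omega(X)\oplus\overline{\Omega_0(X)},
\end{equation}
functorially in $X$. The space $H^1(M,\C)=\Omega(M)$ is spanned by the forms $\dlog u$, where $u$ is a cross-ratio.

\begin{prop}\label{p1}
Let $\alpha:\pih(X)\to\Pi$ be open. For each $I$, let $f_I$ be a pencil through which $p_I\alpha$ factors. Suppose that $f_I\neq f_{I'}$ whenever $|I\cap I'|=3$. Then there is a unique morphism $y:X\to M$ such that, for every prime $\ell$, the map
\[ \alpha^*:H^1(M,\Q_\ell)\to H^1(X,\Q_\ell) \]
is a nonzero multiple of $y^*$. Each $y_I$ is nonconstant and factors through $f_I$.
\end{prop}

\begin{proof}
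A nonconstant function $u$ is recovered from the ratio $\dlog(1-u)/\dlog u=u/(u-1)$. So $y_I$ is determined by the restriction of $y^*$ to $\Omega(M_I)$, up to a scalar. This gives uniqueness.

Suppose first that $m=5$. Choose coordinates $\xi,\eta$ on $M$ in which the five maps $p_I$ are
\[ \xi,\qquad \eta,\qquad \frac{\xi}{\eta},\qquad \frac{1-\xi}{1-\eta},\qquad \frac{\xi(1-\eta)}{\eta(1-\xi)}. \]
Let $f_k:X\to C_k$ be the corresponding pencils, and let $\Lambda_k$ be the $\C(X)$-line of rational $1$-forms generated by the forms on $C_k$. These five lines are distinct. Let $\mathcal L$ be the space of linear maps $\iota:\Omega(M)\to\Omega(X)$ that send each $\Omega(M_I)$ into $f_I^*\Omega(C_I)$.

Given $\iota\in\mathcal L$, let $a,a',b,b',c$ be the images of the logarithmic differentials of $\xi,\,1-\xi,\,\eta,\,1-\eta,\,\xi-\eta$. Then
\begin{gather*}
a,a'\in\Lambda_1,\qquad b,b'\in\Lambda_2,\qquad a-b,\ c-b\in\Lambda_3,\\
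a'-b',\ c-b'\in\Lambda_4,\qquad a-b-a'+b'\in\Lambda_5 .
\end{gather*}
If $a=0$, these conditions give in turn $b=0$, then $a'=b'$, then $a'=b'=0$, and finally $c=0$. By symmetry, a nonzero $\iota$ does not kill $\dlog u$ for any cross-ratio $u$.

Next, $\dim\mathcal L\leq1$. Indeed, let $\iota\neq0$ and $\tilde\iota$ lie in $\mathcal L$. Then $\tilde a=\phi a$ and $\tilde b=\psi b$, with $\phi\in\C(C_1)$ and $\psi\in\C(C_2)$. The condition on $\Lambda_3$ forces $\phi=\psi$, so $\phi$ is constant. Then $\tilde\iota-\phi\iota$ kills $\dlog\xi$, and so it is zero.

Embed $\Q_\ell$ in $\C$, and regard $\alpha^*$ as a map $H^1(M,\C)\to H^1(X,\C)$. It has rank $5$, because $\alpha$ is open. By \eqref{hodge} we have $\alpha^*=\iota_1+\bar\iota_2$ with $\iota_1,\iota_2\in\mathcal L$, where $\bar\iota(v)=\overline{\iota(\bar v)}$. Therefore $\mathcal L$ is spanned by a map $\iota$ of rank at least $3$.

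For this $\iota$, put $u=a'/a\in\C(C_1)$ and $v=b'/b\in\C(C_2)$. Neither function is $0$ or $1$, and $u\neq v$ because $\Lambda_3\neq\Lambda_4$. The conditions on $\Lambda_3$ and $\Lambda_4$ give
\[ c=ra+(1-r)b,\qquad r=\frac{u(1-v)}{u-v}. \]
Since $a,b,c$ are closed, $dr\wedge(a-b)=0$. Write $du=\phi a$ and $dv=\psi b$, where $\phi\in\C(C_1)$ and $\psi\in\C(C_2)$. The equation becomes
\[ \frac{\phi}{u(1-u)}=\frac{\psi}{v(1-v)}. \]
Both sides are therefore equal to a constant $\mu$. If $\mu=0$, then $u,v,r$ are constant and $\iota$ has rank $2$. So $\mu\neq0$.

Define $y$ by $\xi=u/(u-1)$ and $\eta=v/(v-1)$. Then $r=\xi/(\xi-\eta)$, and
\begin{gather*}
\mu a=\dlog\xi,\qquad \mu a'=\dlog(1-\xi),\qquad \mu c=\dlog(\xi-\eta),\\
\mu b=\dlog\eta,\qquad \mu b'=\dlog(1-\eta).
\end{gather*}
These forms are regular on $X$, so $y$ is a morphism to $M$, and $y^*=\mu\iota$. Since $y^*$ commutes with complex conjugation, $\alpha^*$ is a multiple of $y^*$. The morphism $y$ does not depend on $\ell$, because $\mathcal L$ does not. Each $y_I$ is a nonconstant function on $C_I$.

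For general $m$, we obtain a morphism $y_J:X\to M_J$ for each set $J$ of five points. If two such sets meet in $I$, then the maps to $M_I$ agree by the first paragraph, and so do the constants of proportionality. The functions $y_{\{1,2,3,j\}}$ thus define a morphism $y:X\to M$. A map to $M_J$ is determined by any two of its projections to four points. Induction on $|I-\{1,2,3\}|$ then shows that $p_Iy=y_I$ for all $I$.
\end{proof}

\p{Propagation along the boundary.} Let $\overline M$ be the Deligne--Mumford compactification of $M$. Its boundary has normal crossings, and the loops around its components are Dehn twists. So a small loop around a point of a curve that maps to the boundary is a positive multitwist. Let $D_{ij}$ be the divisor on which $i$ and $j$ collide. It maps isomorphically onto $\overline M_{[m]-i}$.

\begin{prop}\label{p2}
Let $y:X\to M$ be dominant. For each $i$, let $\sigma_i$ be an automorphism of $\Pi/N_i$. Assume that $\sigma_i$ permutes the twist groups if $m=5$, and is the identity if $m\geq6$. Let $\beta,\beta':\pih(X)\to\Pi$ be homomorphisms such that $q_i\beta$ and $q_i\beta'$ are conjugate to $\sigma_iq_iy_*$ for every $i$. Then $\beta$ and $\beta'$ are conjugate.
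\end{prop}

\begin{proof}
Choose a normal crossing compactification $\overline X$ to which $y$ extends. There are unique $b_k\in\Pi/N_k$ with $q_k\beta'=c_{b_k}q_k\beta$. Replacing $\beta'$ by $c_x\beta'$ replaces each $b_k$ by $q_k(x)b_k$.

\emph{Step 1: normalization at one divisor.} Fix $i\neq j$, and let $E$ be a boundary divisor of $\overline X$ that dominates $D_{ij}$. Let $H_E<\pih(X)$ be the closed subgroup carried by a punctured tubular neighborhood of a small Zariski open subset of $E$. The loop $\gamma$ around $E$ is central in $H_E$. The groups $q_i\beta(H_E)$ and $q_j\beta(H_E)$ are open, by Fact~\ref{top}.

The element $\beta(\gamma)$ lies in $N_i\cap N_j$ and in no other $N_k$. By Lemma~\ref{cusp}, it lies in a twist group $t$ of type $\{i,j\}$. The same applies to $\beta'$, so after conjugating $\beta'$ we have $\beta'(\gamma)\in t$. Conjugating further by an element of $C(t)$, we arrange that $b_i=1$. Both homomorphisms map $H_E$ into $C(t)$, and so
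\[ \beta'(h)\in\beta(h)\,t\qquad\text{for all }h\in H_E. \]
This gives $b_j=1$.

For $k\neq i,j$, the element $b_k$ conjugates one nontrivial element of $q_kt$ to another, so $b_k\in C(q_kt)$. Its image in $C(q_kt)/q_kt\cong\Pi_{[m]-\{i,k\}}$ centralizes the image of $\beta(H_E)$, which is open. Hence $b_k\in q_kt$. We say that $\beta'$ is now \emph{normalized at $\{i,j\}$}.

\emph{Step 2: all $b_k$ can be made trivial.} Normalize at $\{1,2\}$, and keep the notation $E,\gamma,t$ for this pair. Let $T$ be a generator of $t$ conjugate to a Dehn twist. For $k\geq3$ we have $b_k=q_k(T)^{z_k}$ with $z_k\in\Zh$. We claim that $z_k=z_l$ for all $k,l\geq3$.

Choose $j\notin\{1,2,k,l\}$, and take coordinates $x_1,\dots,x_m$ for the points with $x_2=0$ and $x_j=\infty$. The winding numbers of $x_1/x_l$, $x_l/x_k$ and $x_k/x_1$ are homomorphisms $u,v,w:\Pi\to\Zh$ with $u+v+w=0$. They factor through $q_k$, $q_1$ and $q_l$ respectively. So the number
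\[ u(b_k)+v(b_1)+w(b_l) \]
does not change when $\beta'$ is conjugated. In the normalization at $\{1,2\}$ it equals $\pm(z_k-z_l)$. In the normalization at $\{k,l\}$ it equals $0$, since $v$ vanishes on twist groups of type $\{k,l\}$. This proves the claim.

After conjugating $\beta'$ by $T^{-z_3}$, we have $q_k\beta=q_k\beta'$ for all $k$. Moreover $\beta(\gamma)=\beta'(\gamma)$, since $q_3$ is injective on $t$.

\emph{Step 3: a closure rule.} Let $R<\pi_1(X)$ be the subgroup on which $\beta=\beta'$. Call $h\in\pi_1(X)$ \emph{marked} if $y_*(h)$ is a positive multitwist. Thus $\gamma$ is a marked element of $R$. We claim:
\begin{equation}\label{rule}
\text{if $h\in R$ is marked and $ghg^{-1}\in R$, then $g\in R$.}
\end{equation}
Choose a curve of $y_*(h)$, and a puncture $i$ on a side of it that has at least three punctures. Then $q_iy_*(h)$ is again a positive multitwist. By our assumption on $\sigma_i$, Lemma~\ref{brun} applies to $\beta(h)$. The element $\beta(g)^{-1}\beta'(g)$ is Brunnian and commutes with $\beta(h)$, so it is trivial. This proves \eqref{rule}.

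\emph{Step 4: propagation.} Let $f:\overline X\to\overline C$ be the Stein factorization of the map $\overline X\to\overline M_{[4]}$. The divisor $E$ lies in a fiber $Y$ of $f$. This fiber is connected, and all its components map into the boundary of $\overline M$. So the loops around them are marked.

Triangulate $\overline X$ so that the boundary divisors are subcomplexes and $Y$ is a full subcomplex. The open star of a simplex of $Y$ meets $X$ in a set with the homotopy type of a punctured polydisc. Its fundamental group is abelian and contains a marked element. A \emph{piece} is a component of the preimage of such a set in the universal cover of $X$. The stabilizer of a piece in $\pi_1(X)$ is then abelian and contains a marked element.

By \eqref{rule}, the stabilizer of a piece lies in $R$ as soon as one of its marked elements does. This is the case for a piece $P$ over a vertex whose stabilizer contains $\gamma$. If two pieces over distinct vertices meet, then they share a piece over an edge, and so their stabilizers share a marked element. Let $\widetilde W$ be the component containing $P$ of the union of all pieces. We conclude that every piece in $\widetilde W$ has its stabilizer in $R$. If $g$ preserves $\widetilde W$, then $g\gamma g^{-1}$ stabilizes such a piece, and so $g\in R$ by \eqref{rule}.

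The open stars cover a neighborhood of $Y$, which contains a general fiber of $f$. Let $F$ be the intersection of this fiber with $X$. It carries a normal subgroup $K$ of $\pi_1(X)$, and $K$ preserves $\widetilde W$. So $K<R$. The map $y$ is nonconstant on $F$ and $M$ is affine, so some curve in $F$ has a puncture that maps to the boundary of $\overline M$. Thus $K$ contains a marked element. All conjugates of this element lie in $R$, and \eqref{rule} gives $R=\pi_1(X)$.
\end{proof}

\p{Descent.} The next proposition does not assume that $\alpha$ is open. This will matter in Proposition~\ref{p4}.

\begin{prop}\label{p3}
Let $y:X\to M$ be dominant, and let $\alpha:\pih(X)\to\Pi$ be a homomorphism. Suppose that:
\begin{enumerate}
\item[(a)] $\alpha^*$ is a nonzero multiple of $y^*$ on $H^1(M,\Q_\ell)$, for every $\ell$;
\item[(b)] each $p_I\alpha$ factors through the pencil through which $y_I$ factors;
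\item[(c)] $p_J\alpha$ is open whenever $|J|=5$.
\end{enumerate}
Then $\alpha$ is conjugate to $\sigma y_*$ for some $\sigma\in\GT$.
\end{prop}

\begin{proof}
Suppose first that $m=5$. By Fact~\ref{top} and (A), we may replace $X$ by a general linear section of dimension two, and then by a finite cover of an open subset. So we assume that $X$ is a finite \'etale Galois cover of an open subset of $M$.

Let $\G$, $\HH$ and $\G_i$ be the absolute Galois groups of $\C(M)$, $\C(X)$ and $\C(M_{[5]-i})$. Then $\HH$ is open and normal in $\G$. Let $\kappa:\G\to\Pi$ and $r_i:\G\to\G_i$ be the natural surjections, and regard $\alpha$ as a homomorphism on $\HH$. By (b), we have $q_i\alpha=\alpha_ir_i$ on $\HH$, for some open homomorphism $\alpha_i:r_i(\HH)\to\Pi/N_i$.

\emph{Step 1: inertia.} For a prime divisor $D$ of $\overline M$, let $\mathcal I_D<\G_D<\G$ be any choice of inertia and decomposition groups. The group $\mathcal I_D\cong\Zh$ is central in $\G_D$. Suppose that $D$ dominates $M_{[5]-i}$. Then $r_i(\mathcal I_D)=1$ and $r_i(\G_D)$ is open. By Lemma~\ref{cusp}, $\alpha(\mathcal I_D\cap\HH)$ lies in a twist group contained in $N_i$. Twist groups inject into the abelianization. So by (a), the group $\alpha(\mathcal I_D\cap\HH)$ is trivial exactly when $\kappa(\mathcal I_D)$ is.

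Every divisor meeting $M$ dominates some $M_{[5]-i}$, so $\alpha$ kills $\mathcal I_D\cap\HH$ for all such divisors. For $D=D_{ij}$, the group $\alpha(\mathcal I_D\cap\HH)$ is a nontrivial subgroup of a twist group. Its type is $\{i,j\}$, since it lies in both $N_i$ and $N_j$.

\emph{Step 2: descent of $\alpha_i$.} Fix $j\neq i$ and put $D=D_{ij}$. The map $(r_i,r_j)$ is onto, because $\C(M)$ is generated by the two corresponding cross-ratios. Given $g\in\G_i$, choose $k\in\G$ with $r_i(k)=g$ and $r_j(k)=1$. By Step 1, $\alpha$ maps $\G_D\cap\HH$ into $C(t)$ and $k(\G_D\cap\HH)k^{-1}$ into $C(t')$, where $t$ and $t'$ are twist groups of type $\{i,j\}$. For $h\in\G_D\cap\HH$ we get
\[ q_i\alpha(khk^{-1})=\theta_{t'}\,q_j\alpha(khk^{-1})=\theta_{t'}\,q_j\alpha(h)=\theta_{t'}\theta_t^{-1}\,q_i\alpha(h). \]
By \eqref{theta}, $\theta_{t'}\theta_t^{-1}$ is inner. So $\alpha_ic_g$ is conjugate to $\alpha_i$ on an open subgroup, and everywhere by (A). By (B), $\alpha_i$ extends to $\G_i$.

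An inertia group at a point of $M_{[5]-i}$ is the image of an inertia group of the fiber over that point. By Step 1, the extension of $\alpha_i$ has finite image on it, and hence kills it. The extension therefore factors through an open endomorphism $\sigma_i$ of $\Pi/N_i$. This is an automorphism by Fact~\ref{free}, and $q_i\alpha=\sigma_iq_i\kappa$ on $\HH$. Now apply Step 1 to the divisors $D_{jk}$ with $j,k\neq i$. It shows that $\sigma_i$ takes an open subgroup of each twist group into a twist group. Passing to centralizers, we see that $\sigma_i$ permutes the twist groups.

\emph{Step 3: descent of $\alpha$.} For $g\in\G$, both $\alpha$ and $\alpha c_g$ factor through $\pih(X)$, and they satisfy the hypotheses of Proposition~\ref{p2}. So they are conjugate. By (c) and (B), $\alpha$ extends to $\G$. By Step 1, the extension kills the inertia groups of all divisors of $M$, since $\Pi$ is torsion free. These groups normally generate $\ker\kappa$, by purity of the branch locus. Hence $\alpha=\sigma\kappa$ for an open endomorphism $\sigma$ of $\Pi$, and $q_i\sigma=\sigma_iq_i$ by (A).

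It follows that $\sigma(N_i)=\sigma(\Pi)\cap N_i$. This is an open subgroup of $N_i$ generated by three elements, so it equals $N_i$. Thus $\sigma$ is onto, and is an automorphism. It preserves every $N_i$, so its outer class lies in $\GT$ by Theorem~\ref{gt}. This settles the case $m=5$.

\emph{Step 4: more points.} For general $m$ and $|J|=5$, we now know that $p_J\alpha$ is conjugate to $\sigma_J(y_J)_*$ with $\sigma_J\in\GT$. If $J\cap J'$ is a set $I$ of four points, then $\sigma_J$ and $\sigma_{J'}$ have the same outer action on $\Pi_I$, by (A). So all $\sigma_J$ are equal to a single $\sigma$. Applying Proposition~\ref{p2} inductively, we find that $p_J\sigma^{-1}\alpha$ is conjugate to $(y_J)_*$ for every $J$ with $|J|\geq5$. Take $J=[m]$.
\end{proof}

\p{Incompressible homomorphisms.} We can now prove case (ii) of the main theorem. Let $\alpha$ be open and incompressible, and choose pencils $f_I$ by Lemma~\ref{pencil}. We claim that the $n-2$ pencils $f_{\{1,2,3,j\}}$ are algebraically independent.

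If not, their product has image of dimension less than $n-2$. A component of its general fiber gives a finitely generated closed normal subgroup of the image of $\alpha$. This subgroup is trivial by Lemma~\ref{tower}. Passing to the Stein factorization over an open subset, we find that $\alpha$ is compressible, which is a contradiction.

The claim holds for every ordering of the points. So Proposition~\ref{p1} applies, and the resulting morphism $y$ is dominant. Proposition~\ref{p3} shows that $\alpha$ is conjugate to $\sigma y_*$.

Conversely, if $y_*$ is trivial on the fundamental group of a subvariety, then every cross-ratio is constant there, by \eqref{hodge}. So $\sigma y_*$ is incompressible whenever $y$ is dominant.

\p{Finitely generated kernels.} We use one more cited result: in the profinite fundamental group of a hyperbolic curve, every nontrivial finitely generated closed normal subgroup is open \cite[Theorem 1.5]{mt}.

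\begin{prop}\label{p4}
Let $\alpha:\pih(X)\to\Pi$ be open, with finitely generated kernel. Then $\alpha$ is conjugate to $\sigma y_*$ for some morphism $y:X\to M$ and some $\sigma\in\GT$. Moreover, $y_J$ is dominant whenever $|J|=5$.
\end{prop}

\begin{proof}
Let $U$ be the image of $\alpha$, and put $K_J=\ker(p_J\alpha)$. Each $K_J$ is finitely generated, being an extension of an open subgroup of $\ker p_J$ by $\ker\alpha$.

Choose pencils $f_I:X\to C_I$ by Lemma~\ref{pencil}. The induced open homomorphism $\pih(C_I)\to\Pi_I$ has finitely generated kernel, so it is injective by the result just quoted. Hence $K_I=\ker(f_I)_*$. The groups $U\cap\ker p_I$ are distinct, as one sees from powers of Dehn twists. So the pencils are distinct. Proposition~\ref{p1} gives a morphism $y$, and $y_J$ is dominant for $|J|=5$.

We show by induction on $k\geq3$ that $(y_{[k]})_*$ kills $K_{[k]}$. The case $k=3$ is trivial. For $k\geq4$, let $L$ and $K$ be the images of $K_{[k-1]}$ and $K_{[k]}$ under $(y_{[k]})_*$. By induction, $L$ lies in the free group $\ker(\Pi_{[k]}\to\Pi_{[k-1]})$. Put $I=\{1,2,3,k\}$. The group $p_I\alpha(K_{[k-1]})$ is open, so $(f_I)_*(K_{[k-1]})$ is open in $\pih(C_I)$. Since $y_I$ is a nonconstant map through $C_I$, the group $p_I(L)$ is open. On the other hand $p_I(K)=1$, because $K_{[k]}<K_I$. Lemma~\ref{normal} gives $K=1$.

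Taking $k=m$, we get $y_*=\rho\alpha$ for a homomorphism $\rho:U\to\Pi$. Let $\varpi:M'\to M$ be the finite \'etale cover with $\pih(M')=U$. We check the hypotheses of Proposition~\ref{p3} for $\varpi$ and $\rho$. Condition (a) holds because $y^*=\alpha^*\rho^*$ is proportional to $\alpha^*\varpi^*$, and $\alpha^*$ is injective on $H^1(M',\Q_\ell)$. Condition (b) holds because $p_I\rho$ kills $U\cap\ker p_I$. Condition (c) holds because $y_J$ is dominant for $|J|=5$.

So $\rho$ is the restriction of an automorphism of $\Pi$ whose outer class lies in $\GT$. Composing $y_*=\rho\alpha$ with the inverse of this automorphism proves the proposition.
\end{proof}

It remains to prove uniqueness in the main theorem. Since $\GT$ acts on $H^1$ by scalars, $y$ must be the morphism of Proposition~\ref{p1}. The map $(y_I)_*$ is open, so by (A) the outer action of $\sigma$ on $\Pi_I$ is determined by $\alpha$. By Theorem~\ref{gt}, so is $\sigma$. This completes the proof of the main theorem.

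\section{Generalities}

We now pass from $\Pi$ to related groups, proving the corollaries, and then describe the limits of the method.

\begin{proof}[Proof of Corollary \ref{c1}]
Suppose first that $\Delta=\Gamma$. The main theorem gives $y:X\to M$ such that $y_*:\widehat G\to\Pi$ is an isomorphism. Since $G$ is residually finite, $G\to\Gamma$ is injective. If $y$ is dominant, the image has finite index. It is also dense in $\Pi$, so it is all of $\Gamma$.

For $n=4$, the morphism $y$ is dominant by Proposition~\ref{p4}. Suppose instead that $X$ is aspherical and $G$ is good. The group $\Gamma$ is good, being an iterated extension of finitely generated free groups. So $y^*$ is injective on $H^{n-2}(M,\F_2)\neq0$. Hence $y$ does not factor through an affine algebraic set of dimension less than $n-2$, and $y$ is dominant.

Next let $\Delta=B_n/Z$ or $\Mod^+(S)$. By Theorem~\ref{gt}, conjugation identifies $\widehat\Delta$ with the preimage in $\Aut(\Pi)$ of a subgroup of $\Sym(m)$, and lifts of elements of $\GT$ normalize it. Let $\alpha:\widehat G\to\widehat\Delta$ be an isomorphism. Let $X_0\to X$ be the cover with group $G_0=G\cap\alpha^{-1}(\Pi)$. By the main theorem, after changing $\alpha$ by an automorphism of $\widehat\Delta$, we have $\alpha=y_*$ on $G_0$ for some $y:X_0\to M$.

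An element $g\in G$ gives a deck transformation $d$ of $X_0$, and $\alpha(g)$ gives a permutation $\pi$ acting on $M$. The morphisms $yd$ and $\pi y$ induce conjugate homomorphisms, so they are equal by uniqueness. There is therefore an element $\delta\in\Delta$ with $y_*c_g=c_\delta y_*$ on $G_0$. Then $\alpha(g)$ and $\delta$ act in the same way on $\Pi$, so $\alpha(g)=\delta$. Thus $\alpha$ embeds $G$ as a dense subgroup of $\Delta$. Surjectivity follows as before.

Finally let $\Delta=PB_n\cong\Gamma\times\Z$. The projection $\widehat G\to\Pi$ has kernel $\Zh$, so up to an automorphism of $\Pi$ it is induced by a morphism $y$. The map $H_1(G,\Z)\to H_1(\Gamma,\Z)$ is a surjection of free abelian groups with kernel $\Z$. A retraction onto this kernel gives $e:G\to\Z$. Then $(y_*,e):G\to\Gamma\times\Z$ induces an isomorphism of completions, and so it is injective. In the two stated cases $y$ is dominant, by the same arguments as above. The image then contains $[\Gamma,\Gamma]$ and surjects onto the abelianization, so it is everything.
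\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
The main theorem gives $y:X\to M$ inducing an isomorphism on $H^1(\,\cdot\,,\Z)$. Every class in $H^1(M,\Z)$ is the class of a unit, and by \eqref{hodge} a unit is determined by its class up to a constant. So every unit on $X$ is pulled back from $M$. The units generate the coordinate ring of $X$, so $y$ is a closed embedding.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c3}]
Let $\alpha_0$ be the given homomorphism, and let $\Gamma'$ be its image. The completion of $\alpha_0$ satisfies (i) or (ii), since its kernel is the closure of $\ker\alpha_0$. So $\Psi\alpha_0=y_*$ for some morphism $y$ and some $\Psi\in\Aut(\Pi)$. In particular $\Psi$ restricts to an injection $\Gamma'\to\Gamma$. Bell and Margalit \cite{bm} proved that, for $m\geq5$, every injection of a finite index subgroup into the extended mapping class group of $S$ is conjugation by an element of that group. Up to inner automorphisms, such an element acts on $\Gamma$ as a permutation of the points of $M$ does, possibly followed by complex conjugation. Composing $y$ with the inverse of this map of $M$ gives the result.
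\end{proof}

\p{Limits of the theorem.} Some hypothesis such as (i) or (ii) is needed. A once-punctured curve of large genus has a fundamental group that surjects onto $\Gamma$, and it has no nonconstant morphism to $M$. In case (i), the morphism $y$ need not be dominant when $n\geq5$, since a general linear section of $M$ of dimension two has fundamental group $\Gamma$.

Two questions remain open for $n\geq5$. First, we have not proved that the injection in Corollary~\ref{c1} is onto without the additional hypothesis. Second, suppose that $\alpha$ satisfies the hypotheses of Proposition~\ref{p1} but neither (i) nor (ii). We then obtain a morphism $y$, and Proposition~\ref{p3} identifies $\alpha$ with $\sigma y_*$ after projection to any five points. We have not proved that they agree before projection.

\end{document}
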